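\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Ca}{\mathbf C}
\newcommand{\Hac}{\mathcal H^{(ac)}}
\newcommand{\HS}{\mathfrak S_2}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Channels, rigidity and a sum rule]{Scattering channels, rigidity and a sum rule for Hankel operators}
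\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the absolutely continuous (a.c.) spectrum of Hankel operators $H$ in $L^2(\R_+)$ without assuming positivity, smoothness or any asymptotic behavior of the kernel. Each point of the unit circle is shown to carry at most one scattering channel. In particular, the a.c.\ multiplicity of $|H|$ never exceeds the number of discontinuities of a bounded symbol, whatever their nature. For self-adjoint $H$, the a.c.\ part consists of a part symmetric about zero and of two simple channels attached to $t=0$ and $t=\infty$. We prove an analogue of Remling's theorem for each of these channels. As a consequence, a bounded self-adjoint Hankel operator with the same essential spectrum and a.c.\ multiplicity as the Carleman operator $\Ca$ differs from $\Ca$ by a compact operator. Finally, we express the Hilbert--Schmidt norm of $H-\Ca$, finite or not, in spectral terms. This gives necessary and sufficient conditions of Killip--Simon type for perturbations of the Carleman operator and of the Hilbert matrix.
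\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.} A Hankel operator acts in $L^2(\R_+)$ as
\[
(Hf)(t)=\int_0^\infty h(t+s)f(s)\,ds .
\]
Equivalently, its matrix in the Laguerre basis $l_n(t)=\sqrt2L_n(2t)e^{-t}$ has the form $(h_{j+k})_{j,k\geq0}$; see \cite{Pe}. We take the matrix as the definition, assume only that $\sum|h_n|^2<\infty$, and let $H$ be the closure of the operator defined on the span of the $l_n$. It is self-adjoint if the $h_n$ are real (see subs.~2.1). The basic example is the Carleman operator $\Ca$, for which $h(t)=t^{-1}$ and $h_n=\int_{-1}^1x^ndx$. Its spectrum $[0,\pi]$ is absolutely continuous (a.c.) of multiplicity two. The kernel $t^{-1}e^{-t}$ gives the Hilbert matrix $\Gamma$, with $h_n=(n+1)^{-1}$.

A.~V.~Megretskii, V.~V.~Peller and S.~R.~Treil \cite{MPT} described all bounded self-adjoint Hankel operators up to unitary equivalence. On the a.c.\ spectrum the only restriction on the multiplicity function $\nu$ is
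\begin{equation}\label{MPT}
|\nu(\lambda)-\nu(-\lambda)|\leq2 .
\end{equation}
The relation between the a.c.\ spectrum and the kernel has been studied for special classes. J.~S.~Howland \cite{Ho1} showed that every jump of a piecewise smooth symbol contributes one band to the a.c.\ spectrum of $|H|$; scattering theory for symbols with jumps is due to A.~Pushnitski and D.~R.~Yafaev \cite{PY}. Kernels behaving like $t^{-1}$ were treated in \cite{Ho2,Y2}. The kernels
\begin{equation}\label{P}
h(t)=P(\ln t)\,t^{-1}
\end{equation}
were analyzed by Yafaev \cite{Y3} for polynomial $P$, and by Pushnitski and A.~Sobolev \cite{PS} for periodic $P$. For positive operators, see \cite{PT,Pu}.

These papers exhibit a resemblance to one-dimensional Schr\"odinger operators, whose origin is described as mysterious both in \cite{Y3} and in the recent work \cite{Pu}. Our aim is to find the one-dimensional structure present in the a.c.\ spectrum of \emph{every} Hankel operator, and then to use it to pass from the spectrum back to the kernel.

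\medskip

{\bf 1.2.} Let $S$ be the shift, $Sl_n=l_{n+1}$, and let $\Hac$ be the a.c.\ subspace of $A=H^*H$. For $|\zeta|=1$, we define the \emph{channel}
\[
\mathcal N_\zeta=\{f\in\Hac:\ \|(S-\zeta)e^{-iTA}f\|\to0\ \text{as}\ T\to+\infty\}.
\]
A function $\omega$ on the unit circle is called a symbol of $H$ if $h_n=(2\pi)^{-1}\int_0^{2\pi}\omega(e^{i\theta})e^{in\theta}d\theta$. We write $\Lambda_\Sigma$ for multiplication by $\lambda$ in $L^2(\Sigma)$. Such sets $\Sigma\subset\R$ are considered up to Lebesgue null sets.

\begin{theorem}\label{T1}
Let $H$ be a Hankel operator, not necessarily bounded or self-adjoint.
\begin{enumerate}[\rm(i)]
\item Every channel $\mathcal N_\zeta$ reduces $|H|$, and the spectrum of $|H|$ on it is simple.
\item If $Hp(S)$ extends to a compact operator for a polynomial $p\neq0$, then $\Hac$ is the orthogonal sum of the $\mathcal N_\zeta$ with $p(\zeta)=0$. In particular, if $H$ has a bounded symbol which is continuous outside $N$ points, then the a.c.\ spectrum of $|H|$ has multiplicity at most $N$.
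\item If $H=H^*$, then the a.c.\ part of $H$ is unitarily equivalent to
\begin{equation}\label{dec}
\Lambda_{\Sigma_0}\oplus\Lambda_{\Sigma_\infty}\oplus B\oplus(-B),\qquad B\geq0 .
\end{equation}
The first two terms are the restrictions of $H$ to $\mathcal N_1$ and $\mathcal N_{-1}$, and $\Sigma_j\cap(-\Sigma_j)=\varnothing$ for $j=0,\infty$.
\end{enumerate}
\end{theorem}

States in $\mathcal N_1$ escape to infinite frequency, and those in $\mathcal N_{-1}$ to zero frequency. We associate them with the ends $t=0$ and $t=\infty$. Thus the number $2$ in \eqref{MPT} counts the ends of $\R_+$.

\medskip

{\bf 1.3.} Let now $H=H^*$. Put $e=l_0$, $u=He$, and let $K=HS$ be the Hankel operator with matrix $(h_{j+k+1})$. The \emph{Weyl function} of $H$ is
\begin{equation}\label{M}
M(\lambda)=\lambda+((K-\lambda)^{-1}u,u)=\lambda+\int\frac{d\rho(x)}{x-\lambda}.
\end{equation}
The functions $M(\lambda)$ and $-M(-\lambda)$ replace the two half-line $m$-functions of a Schr\"odinger operator. Accordingly, we set $\Delta(\lambda)=M(\lambda)-M(-\lambda)$ and, for a.e.\ real $\lambda$,
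\begin{equation}\label{tau}
\begin{split}
\tau(\lambda)&=\frac{4\Im M(\lambda+i0)\Im M(-\lambda+i0)}{|\Delta(\lambda+i0)|^2}\\
&=1-\Big|\frac{M(\lambda+i0)-M(-\lambda+i0)}{\Delta(\lambda+i0)}\Big|^2 .
\end{split}
\end{equation}
These definitions make sense for any finite positive measure $\rho$. We call $M$ \emph{reflectionless} on $\Sigma$ if $\tau=1$ a.e.\ on $\Sigma$.

Let $(D_af)(t)=a^{1/2}f(at)$ and $e_a=D_ae$. The Hankel operator $H_a=D_a^*HD_a$ has kernel $a^{-1}h(t/a)$. We denote its Weyl function by $M_a$. The next result is a counterpart of C.~Remling's theorem \cite{Re1} on right limits of Jacobi matrices.

\begin{theorem}\label{T2}
Let $H$ be a self-adjoint Hankel operator.
\begin{enumerate}[\rm(i)]
\item Suppose that $a_n\to\infty$ and $\sup_n\|He_{a_n}\|<\infty$. Then every limit point of the sequence $M_{a_n}$ is reflectionless on $\Sigma_0$.
\item We have
\begin{equation}\label{low}
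\liminf_{a\to\infty}\|He_a\|^2\geq\int_{\Sigma_0}|\lambda|\,d\lambda .
\end{equation}
\end{enumerate}
Both assertions hold for $a\to0$ with $\Sigma_\infty$ in place of $\Sigma_0$.
\end{theorem}

For $H=\Ca$ both sides of \eqref{low} equal $\pi^2/2$. If the a.c.\ spectrum is $[0,\infty)$ with multiplicity two, as was found in \cite{Y3} for monic polynomials $P$ of positive even degree, then $\|He_a\|\to\infty$ at both ends. So growth of the kernel, in this averaged sense, is necessary for such a spectrum.

Theorem~\ref{T2} leads to a rigidity result of the type discovered for Jacobi matrices by E.~A.~Rakhmanov and S.~A.~Denisov (see \cite{De}).

\begin{theorem}\label{T3}
Let $H$ be a bounded self-adjoint Hankel operator such that $\spec_{\rm ess}(H)\subset[0,\pi]$.
\begin{enumerate}[\rm(i)]
\item If the a.c.\ spectrum of $H$ has multiplicity two a.e.\ on $[0,\pi]$, then $H-\Ca$ is compact.
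\item If $h_n=\int_0^1x^nd\eta(x)$ with a measure $\eta\geq0$ and the a.c.\ multiplicity of $H$ is positive a.e.\ on $[0,\pi]$, then $nh_n\to1$.
\end{enumerate}
\end{theorem}

\medskip

{\bf 1.4.} This rigidity has an exact quantitative form. Put $F(x)=0$ for $0\leq x\leq\pi$,
\[
F(x)=\frac4\pi\int_\pi^xy\arccos\frac\pi y\,dy\quad(x>\pi),\qquad F(-x)=2x^2-F(x)\quad(x>0).
\]
Then $F>0$ outside $[0,\pi]$, and $F(x)$ is of order $(x-\pi)^{3/2}$ as $x\downarrow\pi$. We also need the probability density
\[
w(\lambda)=2\pi^{-2}\lambda\arccosh(\pi/\lambda),\qquad0<\lambda<\pi .
\]

\begin{theorem}\label{T4}
For every bounded self-adjoint Hankel operator $H$,
\begin{equation}\label{SR}
\|H-\Ca\|_2^2=\Tr F(H)+\int_0^\pi w(\lambda)\ln\frac1{\tau(\lambda)}\,d\lambda ,
\end{equation}
where all three terms take values in $[0,\infty]$. In particular, $H-\Ca$ is Hilbert--Schmidt, that is, $\int_0^\infty|th(t)-1|^2t^{-1}dt<\infty$, if and only if
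\begin{enumerate}[\rm(a)]
\item $\spec_{\rm ess}(H)\subset[0,\pi]$, and the eigenvalues of $H$, counted with multiplicity, satisfy
\[
\sum_{\lambda_j>\pi}(\lambda_j-\pi)^{3/2}+\sum_{\lambda_j<0}\lambda_j^2<\infty;
\]
\item $\int_{-\pi}^\pi w(|\lambda|)\ln\rho'(\lambda)\,d\lambda>-\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T5}
Let $H$ be a bounded self-adjoint Hankel operator. Then $H-\Gamma$ is Hilbert--Schmidt if and only if both $H$ and $K$ satisfy condition {\rm(a)} and $\int_0^\pi w(\lambda)\ln\rho'(\lambda)\,d\lambda>-\infty$.
\end{theorem}

These are Hankel versions of the theorem of R.~Killip and B.~Simon \cite{KS}. We stress that nothing is assumed a priori about $H-\Ca$: the spectral conditions themselves force it to be small. In the opposite direction, (b) and the Kato--Rosenblum theorem for $H^2$, $K^2$ show that Hilbert--Schmidt Hankel perturbations preserve the a.c.\ spectrum of $\Ca$, as in the theorem of P.~Deift and Killip \cite{DK}. The smooth method of \cite{Y2,Y3} requires an additional logarithmic weight.

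\medskip

{\bf 1.5.} Our starting point is the identity $K^2=H^2-(\cdot,u)u$, which is central to the inverse spectral theory of \cite{MPT,GG,GP1}. In Section~2 we prove Theorem~\ref{T1} by studying the asymptotic values of $S$. These are ``symbols'' in the sense of R.~W.~Carey and J.~D.~Pincus \cite{CP}. Theorem~\ref{T2} is proven in Section~3 by comparing the current in a channel with its largest possible value. That argument was suggested by the dynamical interpretation of reflection \cite{BRS} and by the Landauer formula (see \cite{BJLP}). In Section~4 we construct Weyl solutions, which are close to functions used in \cite{AAK}, and prove Theorem~\ref{T3}. The exponential representation of $\Delta$ is used as in \cite{Re2}. Section~5 is devoted to the sum rule. The scheme of combining a step-by-step rule with semicontinuity is taken from \cite{KS}. Since no coefficient stripping is available here, we obtain the step-by-step rule from a Lax type equation for the dilations of $K$. A technical lemma is placed in the Appendix.

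The scalar product is linear in its first argument, and $x\otimes y=(\cdot,y)x$. We denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the trace and Hilbert--Schmidt norms, by $\HS$ the Hilbert--Schmidt class, and by $c$ various positive constants.

\section{Scattering channels}

{\bf 2.1.} Let $\hat f(z)=\int_0^\infty e^{-zt}f(t)dt$. In this representation $S_a=D_aSD_a^*$ is multiplication by $(z-a)/(z+a)$, and $\hat e_a(z)=\sqrt{2a}/(z+a)$. We have $S_a^*S_a=I$, $S_aS_a^*=I-e_a\otimes e_a$ and $(f,e_a)=\sqrt{2a}\hat f(a)$. Moreover,
\begin{equation}\label{Mob}
S_a=(S-r)(I-rS)^{-1},\quad e_a=\sqrt{1-r^2}\,(I-rS)^{-1}e,\quad r=\frac{a-1}{a+1},
\end{equation}
and hence
\begin{equation}\label{gen}
(He_a,e_a)=(1-r^2)\sum_{n\geq0}(n+1)h_nr^n .
\end{equation}

For unbounded $H$ we use a theorem of P.~G\'erard and Pushnitski \cite{GP2}: if $(h_n)\in\ell^2$, then the minimal and the maximal operators defined by the matrix $(h_{j+k})$ coincide. Thus $H^*$ is the Hankel operator with entries $\bar h_n$, and $f\in\mathcal D(H)$ if and only if $Sf\in\mathcal D(H)$. Further,
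\begin{equation}\label{K}
K=HS=S^*H,\qquad K^*K=H^*H-H^*e\otimes H^*e .
\end{equation}
The same facts hold for $S_a$, $e_a$ and $K_a=HS_a$. Indeed, $S$ is a contraction in the graph norms of $H$ and $H^*$, so the series \eqref{Mob} converge in these norms. Therefore $H$ has a Hankel matrix in the basis $S_a^ne_a$ and lies between the corresponding minimal and maximal operators.

Recall that $A=H^*H$, and put $R=(A+I)^{-1}$.

\begin{lemma}\label{rank}
The commutator $[R,S]$ has rank at most two.
\end{lemma}

\begin{proof}
Let $R'=(K^*K+I)^{-1}$. By \eqref{K}, $R-R'$ has rank at most one. If $x=SR'g-RSg$, then for all $y\in\mathcal D(H)$
\[
(Hx,HSy)+(x,Sy)=(g,y)-(Sg,Sy)=0 .
\]
Since $S\mathcal D(H)$ has codimension one in $\mathcal D(H)$, the operator $SR'-RS$ also has rank at most one.
\end{proof}

We use Pearson's theorem and the invariance principle \cite[\S6.2]{Y1} in the following form. If $X$ is bounded and $[R,X]$ is trace class, then the limits
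\[
X_\pm=\slim_{T\to\pm\infty}e^{iTA}Xe^{-iTA}=\slim_{T\to\pm\infty}e^{-iTR}Xe^{iTR}
\]
exist on $\Hac$, act in this space and commute with $R$. By Lemma~\ref{rank} this applies to all polynomials in $S$ and $S^*$. The maps $X\mapsto X_\pm$ preserve products and adjoints, and the limits vanish for compact $X$. Hence $S_\pm$ are unitary on $\Hac$, and $\mathcal N_\zeta=\Ker(S_+-\zeta)$ reduces $|H|$.

Let us realize $\Hac$ as a direct integral with respect to $d\mu$ in which $R$ is multiplication by $\mu$. We write $x(\mu)$ for the representative of the a.c.\ component of a vector $x$. If $[R,X]=\sum_jx_j\otimes y_j$ is a finite sum, then
\begin{equation}\label{jump}
X_-(\mu)-X_+(\mu)=2\pi i\sum_jx_j(\mu)\otimes y_j(\mu).
\end{equation}
To see this, integrate the derivative of $(Xe^{iTR}f,e^{iTR}g)$ over $T\in\R$, for $f,g\in\Hac$ with bounded representatives, and apply the Parseval identity.

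\begin{lemma}\label{trace0}
For a.e.\ $\mu$ and all $n\geq1$, we have $\Tr(S_-(\mu)^n-S_+(\mu)^n)=0$.
\end{lemma}

\begin{proof}
Since $\|(I-R)l_j\|\leq\|Hl_j\|=\|S^{*j}He\|\to0$, the telescoping sums
\[
\sum_{j\leq N}([R^m,S^n]l_j,l_j)=\sum_{N-n<j\leq N}(R^ml_{j+n},l_j)
\]
tend to zero as $N\to\infty$. Therefore $m\Tr(R^{m-1}[R,S^n])=\Tr[R^m,S^n]=0$ for all $m\geq1$. If $[R,S^n]=\sum x_j\otimes y_j$ and $E_R$ is the spectral measure of $R$, this means that all moments of the measure $\sum(E_R(\cdot)x_j,y_j)$ vanish. So its a.c.\ density $\sum(x_j(\mu),y_j(\mu))$ is zero. It remains to use \eqref{jump}.
\end{proof}

\medskip

{\bf 2.2.} We can now prove Theorem~\ref{T1}.

(i) Write $[R,S]=x_1\otimes y_1+x_2\otimes y_2$, and let $Q$ be the orthogonal projection onto $\mathcal N_\zeta$. Suppose that $f\in\mathcal N_\zeta$ and that $f(\mu)$ is orthogonal to $y_1(\mu)$ and $y_2(\mu)$ for a.e.\ $\mu$. Then $[R,S]e^{iTR}f=0$, so $e^{-iTR}Se^{iTR}f$ does not depend on $T$. This gives $Sf=\zeta f$, whence $f=0$. Thus the vectors $Q(\mu)y_j(\mu)$, $j=1,2$, span $\Ran Q(\mu)$ for a.e.\ $\mu$. The same argument for $S^*$, which has no eigenvalues of modulus one either, shows that the vectors $Q(\mu)x_j(\mu)$ span this space too.

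Fix $\mu$ outside a null set and omit it from the notation. By \eqref{jump}, the perturbation determinant of the pair $S_+,S_-$ equals
\[
d(z)=\det\big(\delta_{jk}+2\pi i((S_+-z)^{-1}x_k,y_j)\big)_{j,k=1,2},\qquad|z|<1 .
\]
According to Lemma~\ref{trace0},
\[
\frac{d'(z)}{d(z)}=\Tr\big((S_+-z)^{-1}-(S_--z)^{-1}\big)=\sum_{n\geq1}z^{n-1}\Tr(S_+^{*n}-S_-^{*n})=0 .
\]
So $d$ is constant. As $s\uparrow1$, the operators $(1-s)\zeta(S_+-s\zeta)^{-1}$ converge strongly to $Q$. Multiplying $d(s\zeta)$ by $(1-s)^2$ and passing to the limit, we find that $\det\big((Qx_k,Qy_j)\big)=0$. If $\Ran Q$ had dimension two, both $\{Qx_k\}$ and $\{Qy_j\}$ would be bases of it, and this determinant could not vanish. Hence $\dim\Ran Q\leq1$.

(ii) The operator $(I-R)p(S)=(HR)^*Hp(S)$ is compact, so that $(I-R)p(S_+)=0$. Since $I-R$ is injective on $\Hac$, we get $p(S_+)=0$, which is the first assertion. If a bounded symbol $\omega$ is continuous outside $\zeta_1,\dots,\zeta_N$, take $p(\zeta)=\prod(\zeta-\zeta_j)$. Then $Hp(S)$ has the continuous symbol $p\omega$ and is therefore compact.

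(iii) Now $\Hac$ is also the a.c.\ subspace of $H$. Relation \eqref{K} gives $HS_+=S_+^*H$, whence $JS_+=S_+^*J$ for $J=\sgn H$. So $\mathcal N_{\pm1}$ reduce $H$. As $|H|$ has simple spectrum on each of them, the restrictions of $H$ have the stated form. On the orthogonal complement of $\mathcal N_1\oplus\mathcal N_{-1}$ in $\Hac$, the operator $\sgn(iS_+-iS_+^*)$ is unitary, commutes with $|H|$ and anticommutes with $J$. This part of $H$ is therefore equivalent to $B\oplus(-B)$. \qed

\begin{example}\label{ex}
Let $h$ be given by \eqref{P}, where $P\in C^1(\R)$ is real and $P$, $P'$ are polynomially bounded. The operator $I-S^2$ is convolution with $4(te^{-t})'$. So $H(I-S^2)$ is the Hankel operator with kernel
\[
-4\int_0^\infty h'(t+s)se^{-s}ds=O\big((1+|\ln t|)^m(1+t)^{-2}\big)
\]
for some $m$, and it belongs to $\HS$. Hence $B$ is absent from \eqref{dec}, and $\nu(\lambda)+\nu(-\lambda)\leq2$ on the a.c.\ spectrum. This accounts both for the two alternatives in \cite{Y3} (simple spectrum on $\R$ or double spectrum on $\R_+$) and for the fact that the bands of $H$ and $-H$ in \cite{PS} cannot overlap.
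\end{example}

\section{Reflectionless limits}

{\bf 3.1.} From now on $H=H^*$. We put $u_a=He_a$, so that $M_a$ and its measure $\rho_a$ are given by \eqref{M} with $K_a$, $u_a$ in place of $K$, $u$.

The two ends are interchanged by the involution $\mathsf Jl_n=(-1)^nl_n$. The operator $H^\flat=\mathsf JH\mathsf J$ is the Hankel operator with entries $(-1)^nh_n$. By \eqref{Mob}, $\mathsf JS_a\mathsf J=-S_{1/a}$ and $\mathsf Je_a=e_{1/a}$. Therefore
\begin{equation}\label{flat}
(H^\flat)_a=(H_{1/a})^\flat,\quad M^\flat_a(\lambda)=-M_{1/a}(-\lambda),\quad\Sigma_0(H^\flat)=\Sigma_\infty(H).
\end{equation}
Note that $\Ca=\Ca_a=\Ca^\flat=\Gamma+\Gamma^\flat$.

For any function of the form \eqref{M}, we have the standard exponential representation
\begin{equation}\label{xi}
\frac{\Delta(\lambda)}{2\lambda}=1+\int\frac{d\rho(x)}{x^2-\lambda^2}=\exp\int_0^\infty\frac{\xi(\mu)d\mu}{\mu-\lambda^2},\qquad\int_0^\infty\xi\,d\mu=\rho(\R),
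\end{equation}
where $\xi(\lambda^2)=\pi^{-1}\arg\Delta(\lambda+i0)\in[0,1]$ for a.e.\ $\lambda>0$. If $M$ is reflectionless on $\Sigma$, then $\Delta(\pm\lambda+i0)$ is purely imaginary, and so
\begin{equation}\label{half}
\xi(\lambda^2)=1/2\quad\text{for a.e. }\lambda\in\Sigma .
\end{equation}

The following lemma bounds the stationary current through a rank one coupling. Let $\rho$ be a finite positive measure, and let $\wt A=x^2+1\otimes1$ act in $L^2(\rho)$, with spectral measure $\wt E$. Fix $\delta\in(0,1)$ and a real odd function $\varphi\in C_0(\R)$ equal to $1$ on $[\delta,\delta^{-1}]$. Here $C_0(\R)$ consists of the continuous functions vanishing at infinity.

\begin{lemma}\label{Land}
Let $0\leq\wt\Omega\leq I$ commute with $\wt A$, and let $j(\mu)$ be the a.c.\ density of the measure $i(\wt\Omega\wt E(\cdot)1,\varphi)-i(\wt\Omega\wt E(\cdot)\varphi,1)$. Then $\pi^2j(\lambda^2)^2\leq\tau(\lambda)$ for a.e.\ $\lambda\in[\delta,\delta^{-1}]$.
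\end{lemma}

\begin{proof}
Put $v_1=1$, $v_2=\varphi$. Let $W$ and $W'$ be the a.c.\ densities of the matrix measures $(\wt E(\cdot)v_k,v_j)$ and $(\wt\Omega\wt E(\cdot)v_k,v_j)$. Then $W$ is real, $0\leq W'\leq W$ and $|j|=2|\Im W'_{12}|$. These facts imply
\[
j^2\leq\det W .
\]
Indeed, after adding $\ve I$ to $W$, a real congruence reduces the claim to the case $W=I$, where $|W'_{12}|\leq1/2$.

Let $\mathcal F(z)$ be the matrix $((\wt A-z)^{-1}v_k,v_j)$, and let $\mathcal F_0(z)$ be the same matrix for the operator $x^2$. The resolvent identity gives $\mathcal F=N^{-1}\mathcal F_0$ with $N=I+\mathcal F_0\operatorname{diag}(1,0)$, whence $\Im\mathcal F=N^{-1}(\Im\mathcal F_0)(N^*)^{-1}$. By \eqref{xi}, $\det N(\lambda^2)=\Delta(\lambda)/(2\lambda)$. For a.e.\ $\lambda\in[\delta,\delta^{-1}]$,
\[
2\lambda\Im\mathcal F_0(\lambda^2+i0)=\Im M(\lambda+i0)\begin{pmatrix}1&1\\1&1\end{pmatrix}+\Im M(-\lambda+i0)\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
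\]
Thus $\pi^2\det W(\lambda^2)=\det\Im\mathcal F(\lambda^2+i0)=\tau(\lambda)$.
\end{proof}

\medskip

{\bf 3.2.} Let us prove Theorem~\ref{T2}. By \eqref{flat} it suffices to consider $a_n\to\infty$. We write the index $n$ for $a_n$. Assume that $M_n$ converges. Then $\rho_n$ converges on $C_0(\R)$ to a finite measure; in this subsection $\rho$, $M$ and $\tau$ refer to the limit. Replacing $H$ by $-H$ changes $\Sigma_0$ into $-\Sigma_0$ and does not change the even function $\tau$. So we only have to show that $\tau=1$ a.e.\ on $\Sigma_0\cap[\delta,\delta^{-1}]$. Let $X$ be the image of this set under $\lambda\mapsto\lambda^2$.

\emph{Step 1: filling the channel.} Choose $f\in\mathcal N_1$ in the spectral subspace of $H$ for $[\delta,\delta^{-1}]$ whose spectral measure with respect to $A=H^2$ is the restriction of $(2\pi)^{-1}d\mu$ to $X$. Put $f_T=e^{-iTA}f$ and
\[
\Omega=\int_0^\infty f_T\otimes f_T\,dT .
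\]
By the Parseval identity, $\int_\R|(g,f_T)|^2dT\leq\|g\|^2$. So the integral converges weakly and $0\leq\Omega\leq I$. Also $i[A,\Omega]=f\otimes f$, so that $\Omega$ commutes with $R_z=(A-z)^{-1}$, $\Im z\neq0$, up to an operator of rank one.

\emph{Step 2: the current.} Put $v_n=\varphi(K_n)u_n$ and $\gamma_n(T)=(\varphi(K_n)R_zf_T,R_{\bar z}f_T)$. Since $A=K_n^2+u_n\otimes u_n$, we have $[A,\varphi(K_n)]=u_n\otimes v_n-v_n\otimes u_n$. Integration of $\gamma_n'$ gives
\begin{equation}\label{cur}
i(\Omega R_zu_n,R_{\bar z}v_n)-i(\Omega R_zv_n,R_{\bar z}u_n)=\gamma_n(\infty)-\gamma_n(0).
\end{equation}
For $g\in\mathcal N_1$, formula \eqref{Mob} shows that $(I-S_n^*)g_T\to0$ as $T\to\infty$. Hence, for nonreal $\lambda$,
\[
\big((K_n-\lambda)^{-1}-(H-\lambda)^{-1}\big)g_T=(K_n-\lambda)^{-1}(I-S_n^*)H(H-\lambda)^{-1}g_T\to0 .
\]
Approximating $\varphi$ by linear combinations of resolvents, we get $(\varphi(K_n)-\varphi(H))g_T\to0$. Thus $\gamma_n(\infty)=(R_z^2f,f)$ for each $n$. On the other hand, $S_n^*\to-I$ strongly as $n\to\infty$, so $K_n\to-H$ in the strong resolvent sense and $\gamma_n(0)\to-(R_z^2f,f)$. Consequently, \eqref{cur} tends to $\pi^{-1}\int_X(\mu-z)^{-2}d\mu$.

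\emph{Step 3: passage to the limit.} Since $C_0(\R)$ is separable, we may assume, taking a subsequence, that
\[
(\Omega g_1(K_n)u_n,g_2(K_n)u_n)\to(\wt\Omega g_1,g_2)_{L^2(\rho)},\qquad g_1,g_2\in C_0(\R),
\]
for some operator $0\leq\wt\Omega\leq I$. If $g\in C_0(\R)$ or $g=1$, then $R_zg(K_n)u_n=g^{(n)}(K_n)u_n$, where
\[
g^{(n)}(x)=\frac{g(x)-c_n}{x^2-z},\qquad c_n=\Big(1+\int\frac{d\rho_n}{x^2-z}\Big)^{-1}\int\frac{g\,d\rho_n}{x^2-z}.
\]
The functions $g^{(n)}$ converge in $C_0(\R)$ to $(\wt A-z)^{-1}g$.

The vectors $u_n$ are bounded and $(u_n,y)=(e_n,Hy)\to0$ for $y\in\mathcal D(H)$. In view of the strong resolvent convergence of $K_n$, it follows that $g(K_n)u_n\to0$ weakly for $g\in C_0(\R)$. Therefore the rank one commutator of Step~1 disappears in the limit, and $\wt\Omega$ commutes with $\wt A$. Now Step~2 yields
\[
i\int\frac{d(\wt\Omega\wt E(\mu)1,\varphi)-d(\wt\Omega\wt E(\mu)\varphi,1)}{(\mu-z)^2}=\frac1\pi\int_X\frac{d\mu}{(\mu-z)^2}
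\]
for all nonreal $z$. So $j=1/\pi$ a.e.\ on $X$, and Lemma~\ref{Land} gives $\tau\geq1$. Since $\tau\leq1$, assertion (i) follows.

If the left-hand side of \eqref{low} is finite, choose a sequence $a_n$ realizing it such that $M_n$ converges. By \eqref{xi}, \eqref{half} and the relation $\Sigma_0\cap(-\Sigma_0)=\varnothing$,
\[
\lim\|u_n\|^2\geq\rho(\R)=\int_0^\infty\xi(\lambda^2)\,2\lambda\,d\lambda\geq\int_{\Sigma_0}|\lambda|\,d\lambda .
\]
This proves (ii). \qed

\begin{example}
Let $P(x)=\cos\big((1+x^2)^{1/4}\big)$ in \eqref{P}. Then $\|H\|\leq\pi$. By dominated convergence, $\Ca$, $-\Ca$ and $0$ are strong limit points of $H_a$ at both ends. Hence $\spec(H)=[-\pi,\pi]$, while $\Sigma_0=\Sigma_\infty=\varnothing$ by \eqref{low}. In view of Example~\ref{ex}, this spectrum is purely singular.
\end{example}

\section{Weyl solutions. Rigidity}

{\bf 4.1.} In the rest of the paper $H$ is bounded and self-adjoint. For $\Im\lambda\neq0$, put
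\[
f_{\lambda,a}=e_a-S_a(K_a-\lambda)^{-1}u_a,\qquad f_\lambda=f_{\lambda,1}.
\]
Writing an arbitrary vector as $f=\alpha e_a+S_ag$, we see that $f_{\lambda,a}$ is, up to a factor, the only solution of the equation $Hf=\lambda S_a^*f$. Clearly,
\begin{equation}\label{ImM}
\Im M_a(\lambda)=\|f_{\lambda,a}\|^2\Im\lambda .
\end{equation}
Define the \emph{Weyl solution} $\psi_\lambda$ by $\hat f_\lambda(z)=\psi_\lambda(z)\hat e(z)$; then $\psi_\lambda(1)=1$. Let $\Theta_a$ be multiplication of $\hat f$ by $(z+1)/(z+a)$, and put $\partial=a\,d/da$.

\begin{lemma}\label{Weyl}
For all $a>0$ we have $\psi_\lambda(a)\neq0$ and
\begin{gather}
f_{\lambda,a}=a^{1/2}\psi_\lambda(a)^{-1}\Theta_af_\lambda,\label{W1}\\
((K_a-\lambda)^{-1}u_a,e_a)=-2\,\partial\ln\psi_\lambda(a),\label{W2}\\
(H^2-\lambda^2)f_{\lambda,a}=-\lambda(S_au_a+M_a(\lambda)e_a),\label{W3}\\
-\lambda\Delta_a(\lambda)(H^2-\lambda^2)^{-1}e_a=f_{\lambda,a}+f_{-\lambda,a},\label{W4}\\
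\Delta_a(\lambda)\psi_\lambda(a)\psi_{-\lambda}(a)=\Delta(\lambda).\label{W5}
\end{gather}
\end{lemma}

\begin{proof}
Since $\Theta_a$ is a real power series in $S$, we have $H\Theta_a=\Theta_a^*H$. Also $\Theta_a^*S_a=S\Theta_a$, both being Toeplitz operators with symbol $(z-1)/(z+a)$. Hence $\Theta_af_\lambda$ solves $Hf=\lambda S_a^*f$ and is a nonzero multiple of $f_{\lambda,a}$. Taking the scalar product with $e_a$, we find the factor and get \eqref{W1}.

Thus $\hat f_{\lambda,a}=\hat e_a\psi_\lambda/\psi_\lambda(a)$. Expanding $\psi_\lambda$ in powers of $(z-a)/(z+a)$, we obtain $(f_{\lambda,a},S_ae_a)=2a\psi_\lambda'(a)/\psi_\lambda(a)$, which is \eqref{W2}.

Omitting the indices, we have $SS^*f=f-e$ and $(S^*f,u)=\lambda-M(\lambda)$. Therefore
\[
HS^*f=SH(f-e)+(S^*f,u)e=\lambda f-Su-M(\lambda)e .
\]
This gives \eqref{W3}. Adding \eqref{W3} for $\lambda$ and $-\lambda$, we get \eqref{W4}.

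Finally, $H$ commutes with complex conjugation, so $((H^2-\lambda^2)^{-1}e_a,e)=((H^2-\lambda^2)^{-1}e,e_a)$. By \eqref{W1} and \eqref{W4}, this is \eqref{W5} multiplied by $\psi_\lambda(a)+\psi_{-\lambda}(a)$. The latter function is analytic in $a$ and equals $2$ at $a=1$, so \eqref{W5} follows by continuity.
\end{proof}

Let $\sigma_a$ be the spectral measure of $H$ for the vector $e_a$. By \eqref{W4},
\begin{equation}\label{sigma}
\frac{2\lambda}{\Delta_a(\lambda)}=\int\frac{\lambda^2\,d\sigma_a(x)}{\lambda^2-x^2}.
\end{equation}

\begin{example}\label{Car}
Objects related to $\Ca$ will carry the upper index $0$. The Mellin transform turns $\Ca$ into multiplication by $\pi/\cosh\pi k$, and $e$ into a function of modulus $(\cosh\pi k)^{-1/2}$. Hence $d\sigma^0=2\pi^{-1}(\pi^2-x^2)^{-1/2}dx$ on $(0,\pi)$. The function $M^0$ is odd by \eqref{flat}, and so \eqref{sigma} yields
\[
M^0(\lambda)=\Delta^0(\lambda)/2=\sqrt{\lambda^2-\pi^2}.
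\]
Next, let $\kappa=\pi^{-1}\arcsin(\pi/\lambda)$. Then $|\Re\kappa|<1/2$, and $\Re\kappa>0$ if $\Re\lambda>0$. We have $\widehat{\Ca f}(z)=\int_0^\infty\hat f(y)(y+z)^{-1}dy$ and
\[
\int_0^\infty\frac{y^\kappa\,dy}{(y+1)(y+z)}=\lambda\frac{z^\kappa-1}{z-1}.
\]
Thus $\hat f=z^\kappa\hat e$ solves $\Ca f=\lambda S^*f$, that is, $\psi^0_\lambda(z)=z^\kappa$.
\end{example}

\medskip

{\bf 4.2.} Since $Hl_n=S^{*n}He$, a bounded sequence of Hankel operators converges strongly as soon as it converges on the vector $e$.

\begin{proposition}\label{one}
If $\spec_{\rm ess}(H)\subset[0,\pi]$ and $\Sigma_0=[0,\pi]$, then $H_a\to\Ca$ strongly as $a\to\infty$.
\end{proposition}

\begin{proof}
Consider a sequence $a\to\infty$ along which $M_a$ and $\sigma_a$ converge. As $e_a\to0$ weakly, the limit measure $\sigma$ is supported in $[0,\pi]$. By \eqref{sigma}, the function $\xi$ of the limit vanishes on $(\pi^2,\infty)$. By Theorem~\ref{T2} and \eqref{half}, it equals $1/2$ on $(0,\pi^2)$. So the limit of $\Delta_a$ is $\Delta^0$. Since \eqref{sigma} determines a measure on $[0,\pi]$, we have $\sigma=\sigma^0$. It follows that, as $a\to\infty$,
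\[
(He_a,e_a)\to(\Ca e,e)=2,\qquad\|H_ae\|\to\|\Ca e\|.
\]
Any weak limit point $\wt H$ of $H_a$ is thus a Hankel operator with $(\wt He_b,e_b)=2$ for all $b>0$. By \eqref{gen}, $\wt H=\Ca$. Hence $H_ae\to\Ca e$ weakly, and then also in norm.
\end{proof}

Let us prove Theorem~\ref{T3}. There is no negative a.c.\ spectrum, so $B$ is absent from \eqref{dec}.

(i) Here $\Sigma_0=\Sigma_\infty=[0,\pi]$. By Proposition~\ref{one} for $H$ and $H^\flat$, we have $H_a\to\Ca$ strongly at both ends. Put $k_z(t)=(2\Re z)^{1/2}e^{-zt}$. According to F.~F.~Bonsall's criterion \cite{Bo}, a bounded Hankel operator $V$ is compact if $\|Vk_{z_n}\|\to0$ whenever $z_n$ leaves all compact subsets of $\Re z>0$. We check this for $V=H-\Ca$. Put $a_n=|z_n|$. We may assume that $z_n/a_n$ converges to some $z_0$ and that $a_n$ has a limit in $[0,\infty]$.

If $\Re z_0>0$, then $a_n\to0$ or $a_n\to\infty$, and $\|Vk_{z_n}\|=\|(H_{a_n}-\Ca)k_{z_n/a_n}\|\to0$.

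Let $z_0=\pm i$ and $k=k_{z_n}$. Then $S_{a_n}^*k=\zeta_nk$ with $\zeta_n=(z_n-a_n)/(z_n+a_n)\to\pm i$, and $\|S_{a_n}k-\bar\zeta_nk\|^2=1-|\zeta_n|^2\to0$. The identity $(HS_{a_n}k,k)=(Hk,S_{a_n}k)$ now shows that $(Hk,k)\to0$. Since the negative part of $H$ is compact and $k\to0$ weakly, we get $Hk\to0$. In the same way $\Ca k\to0$. This proves (i).

(ii) By \eqref{gen}, $(He_a,e_a)=(1-r^2)\int_0^1(1-rx)^{-2}d\eta(x)\to0$ as $a\to0$. Since $H\geq0$, also $\|He_a\|\to0$. Theorem~\ref{T2} gives $\Sigma_\infty=\varnothing$, and so $\Sigma_0=[0,\pi]$. Proposition~\ref{one} and \eqref{gen} now yield $\sum(n+1)h_nr^n\sim(1-r)^{-1}$ as $r\uparrow1$. By the Hardy--Littlewood Tauberian theorem, $\sum_{n\leq N}(n+1)h_n\sim N$. As $h_n$ is monotone, $nh_n\to1$. \qed

\section{The sum rule}

{\bf 5.1.} We put $V=H-\Ca$. By Lemma~\ref{App},
\begin{equation}\label{U}
F(x)=x^2-4x+U(x),\qquad U(x)=2\int_0^\pi w(\lambda)\ln\Big|\frac{x+\lambda}{x-\lambda}\Big|\,d\lambda .
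\end{equation}
For an odd function $G$, let $Y(G)=G(K)-S^*G(H)$. The same lemma shows that $Y(U)$ is trace class, so we can define
\[
\beta(H)=\tfrac12\Tr Y(U)+\tfrac12(He,\Ca Se).
\]
This functional is bounded and strongly continuous on bounded sets of self-adjoint Hankel operators. Since $\mathsf JS\mathsf J=-S$, we have $\beta(H^\flat)=-\beta(H)$. In particular, $\beta(\Ca)=0$.

We localize the Hilbert--Schmidt norm by setting
\[
\|X\|_{(b)}^2=\frac18\int_1^b\|(I-S_a^2)X\|_2^2\,\frac{da}a,\qquad\Pi=\frac{I+S}2 .
\]
At $z=ik$, the multipliers $I-S_a^2$ and $\Pi$ have squared moduli $16a^2k^2(a^2+k^2)^{-2}$ and $k^2(1+k^2)^{-1}$. Integrating the first of them, we see that $\|X\|_{(b)}$ increases to $\|\Pi X\|_2\leq\infty$ as $b\to\infty$.

\begin{proposition}\label{local}
For every $b>1$,
\begin{equation}\label{loc}
\|V\|_{(b)}^2=\|F(H)^{1/2}\|_{(b)}^2+\mathcal I_b+\beta(H)-\beta(H_b),
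\end{equation}
where the two norms are finite or infinite simultaneously and
\[
\mathcal I_b=\int_1^b\Big(1-\frac14(U'(K_a)u_a,e_a)\Big)\frac{da}a .
\]
\end{proposition}

\begin{proof}
We work at the scale $a$ and omit this index. All matrices are taken in the basis $S^ne$. We put $L=I-S^2$ and note that
\[
\partial e=Se/2,\qquad\partial S=-L/2 .
\]

\emph{Step 1: odd functions.} Let $G$ be an odd real polynomial or $G=U$, and let $X=G(H)$. The operator $\Xi=S^*X-XS=Y(G)^*-Y(G)$ is trace class, real and antisymmetric, and $(\Xi S)_{jj}=X_{j+1,j+1}-X_{j,j+2}$. Therefore
\[
\sum_{j\leq N}(LXL^*)_{jj}=2X_{00}+2\sum_{j\leq N-2}(\Xi S)_{jj}+X_{NN}-X_{N-1,N-1}.
\]
Since $HS^Ne\to0$, we have $X_{NN}\to0$, and these sums converge to
\[
\mathsf t(G):=2(Xe,e)+2\Tr(\Xi S).
\]
For $G(x)=x$ this equals $2(He,e)$. So \eqref{U} implies that
\begin{equation}\label{s1}
\|LF(H)^{1/2}\|_2^2=\|LH\|_2^2-8(He,e)+\mathsf t(U).
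\end{equation}

\emph{Step 2: the Lax equation.} We have $KS=S^*K$, $SK=H-e\otimes u$ and $KS^*=H-u\otimes e$. Hence
\[
4\,\partial K=2(KS-H)=[K,S-S^*]-e\otimes u-u\otimes e .
\]
For a polynomial $G$, it follows that
\[
4\,\partial Y(G)=[G(K),S-S^*]+2(I-S^{*2})X+N,
\]
where $N$ has finite rank and $\Tr N=-2(G'(K)u,e)$. Substitute here $G(K)=S^*X+Y(G)$. The commutator with $Y(G)$ has zero trace, and a direct calculation gives
\[
[S^*X,S-S^*]+2(I-S^{*2})X=-S^*\Xi-\Xi S^*+Xe\otimes e+e\otimes Xe .
\]
The trace of the right-hand side is $\mathsf t(G)$. Thus
\begin{equation}\label{s2}
\mathsf t(G)=2(G'(K)u,e)+4\,\partial\Tr Y(G).
\end{equation}
By the uniform approximation in Lemma~\ref{App}, this identity extends to $G=U$.

\emph{Step 3: the cross term.} Let $\gamma_n$ be the entries of $\Ca$, that is, $\gamma_n=2/(n+1)$ for even $n$ and $\gamma_n=0$ for odd $n$. Clearly, $L\Ca\in\HS$. For $j+k=n$, we have $(L^*L\Ca)_{jk}=2\gamma_n-\gamma_{n+2}-\gamma_{n-2}$, where the last term is omitted if $j<2$. The sum of these entries over $j+k=n$ equals $2\gamma_{n+2}+2\delta_{n,0}$, and the sum of their moduli is $O(n^{-1})$. So if $LH\in\HS$, then
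\[
\Tr(LH\Ca L^*)=2(He,e)+2(He,\Ca S^2e).
\]
On the other hand, $\partial(Se)=S^2e-e/2$ and $(HSe,\Ca Se)=(He,\Ca e)-2(He,e)$. These relations give
\[
\partial(He,\Ca Se)=(He,\Ca S^2e)-(He,e).
\]
Therefore $\Tr(LH\Ca L^*)=4(He,e)+2\,\partial(He,\Ca Se)$. In particular, $\|L\Ca\|_2^2=8$. We obtain
\begin{equation}\label{s3}
\|LV\|_2^2=\|LH\|_2^2-8(He,e)+8-4\,\partial(He,\Ca Se),
\end{equation}
which is trivially true also if $LH\notin\HS$.

Combining \eqref{s1}--\eqref{s3}, we find that
\[
\|LV\|_2^2=\|LF(H)^{1/2}\|_2^2+8-2(U'(K)u,e)-8\,\partial\beta(H_a).
\]
Integration yields \eqref{loc}.
\end{proof}

\medskip

{\bf 5.2.} Next we relate $\mathcal I_b$ to the Weyl functions. For $\Im\lambda>0$ and $b\geq1$, put
\[
q_b(\lambda)=b\,\frac{\psi_{-\lambda}(b)}{\psi_\lambda(b)},\qquad\ell_b(\lambda)=\ln\frac{|\Delta_b(\lambda)|}{2\Im M_b(\lambda)},\qquad\theta_b(\lambda)=\frac{\|\Theta_bf_\lambda\|^2}{\|f_\lambda\|^2}.
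\]
Here $\ell_b\geq-\ln2$ because $\Im\Delta_b\geq\Im M_b$, and $\theta_b\leq1$ because $\|\Theta_b\|\leq1$. Relations \eqref{ImM}, \eqref{W1} and \eqref{W5} show that
\begin{equation}\label{q}
\ln|q_b|=\ell_1-\ell_b-\ln\theta_b .
\end{equation}
Let us replace $U'$ in $\mathcal I_b$ by the function $U'_\ve$ of Lemma~\ref{App} and use \eqref{W2}. This gives
\begin{equation}\label{Ib}
\Big|\mathcal I_b-\int_0^\pi w(\lambda)\ln|q_b(\lambda+i\ve)|\,d\lambda\Big|\leq c\,\ve^{1/2}\ln b,\qquad0<\ve<1,
\end{equation}
with $c$ depending only on $\|H\|$. We set
\begin{gather*}
Z(H)=\int_0^\pi w(\lambda)\ell_1(\lambda+i0)\,d\lambda\in[-\ln2,\infty],\\
\mathcal E(H)=\|\Pi F(H)^{1/2}\|_2^2+Z(H)+\beta(H).
\end{gather*}
By Example~\ref{Car}, $Z(\Ca)=0$.

\begin{lemma}\label{lsc}
Let bounded self-adjoint Hankel operators $H^{(n)}$ converge strongly to $H$, and let $\ve_n\geq0$ tend to zero. Then
\begin{equation}\label{Dconv}
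\int_0^\pi w\ln|\Delta^{(n)}(\lambda+i\ve_n)|\,d\lambda\to\int_0^\pi w\ln|\Delta(\lambda+i0)|\,d\lambda,
\end{equation}
and all these integrals are finite. Moreover, $Z(H)\leq\liminf Z(H^{(n)})$ and $\mathcal E(H)\leq\liminf\mathcal E(H^{(n)})$.
\end{lemma}

\begin{proof}
By \eqref{xi} and \eqref{sigma},
\[
\ln\frac{\Delta(\lambda)}{2\lambda}=\int_{|x|\leq\|H\|}\frac{\xi(x^2)\sgn x}{x-\lambda}\,dx .
\]
So the corresponding functions for $H^{(n)}$, shifted by $i\ve_n$, are bounded in the Hardy space $\mathsf H^2$ of the upper half-plane. They converge pointwise and hence weakly. This gives \eqref{Dconv}.

We have $\Im M(\lambda+i0)=\pi\rho'(\lambda)$, and $\rho^{(n)}\to\rho$ weakly. The entropy $\rho\mapsto\int_0^\pi w\ln\rho'\,d\lambda$ is weakly upper semicontinuous \cite[\S5]{KS}. This proves the assertion on $Z$. The first term of $\mathcal E$ is lower semicontinuous by Fatou's lemma, and $\beta$ is continuous.
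\end{proof}

\medskip

{\bf 5.3.} We now compare $\|\Pi V\|_2^2$ with $\mathcal E(H)$.

\begin{proposition}\label{upper}
If $\spec_{\rm ess}(H)\subset[0,\infty)$, then $\|\Pi V\|_2^2\leq\mathcal E(H)$.
\end{proposition}

\begin{proof}
We may assume that $\mathcal E(H)<\infty$. Then for a.e.\ $\lambda\in(0,\pi)$ the limit $M(\lambda+i0)$ is finite, its imaginary part is positive, and $-\lambda\notin\spec(H)$. Fix such a $\lambda$, and let $z=\lambda+i\ve$, $\ve\downarrow0$. By \eqref{ImM}, $\|f_z\|\to\infty$. At the same time, by \eqref{W3}, the vectors
\[
(S^*-I)f_z=z^{-1}(H-z)f_z=-(H+z)^{-1}(Su+M(z)e)
\]
remain bounded. So do the vectors $(I-S)f_z=S(S^*-I)f_z+e$. Since $I-\Theta_b$ is the product of a bounded operator and $I-S$, we conclude that $\theta_b(\lambda+i0)=1$. By \eqref{q}, $\ln|q_b(z)|$ tends to $\ell_1(\lambda+i0)-\ell_b(\lambda+i0)\in[-\infty,\infty)$.

To pass to the limit in \eqref{Ib}, we observe that \eqref{W4} and \eqref{W5} give
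\[
\frac{q_b}b+\frac b{q_b}+2=\frac{(\psi_z(b)+\psi_{-z}(b))^2}{\psi_z(b)\psi_{-z}(b)}=\Delta(z)\Delta_b(z)\Big[\frac{z((H^2-z^2)^{-1}e,e_b)}{(e,e_b)}\Big]^2 .
\]
The right-hand side is a product of four factors. Each of them is, up to a linear term, the Cauchy transform of a finite measure. By Kolmogorov's weak type inequality, each is bounded in $L^{1/2}(0,\pi)$ uniformly in $\ve\in(0,1)$. Hence $|q_b(\cdot+i\ve)|^{1/8}$ is bounded in $L^1(0,\pi)$, and the positive parts of $\ln|q_b(\cdot+i\ve)|$ are uniformly integrable. Fatou's lemma gives $\mathcal I_b\leq Z(H)-Z(H_b)$. Substituting this into \eqref{loc}, we get
\begin{equation}\label{step}
\|V\|_{(b)}^2\leq\mathcal E(H)-Z(H_b)-\beta(H_b).
\end{equation}

The right-hand side is bounded above, so $\Pi V\in\HS$. Since $\Pi^*e_b=b(b+1)^{-1}e_b$ and $e_b\to0$ weakly, it follows that $Ve_b\to0$. Thus $H_b\to\Ca$ strongly as $b\to\infty$. Therefore $\beta(H_b)\to0$ and, by Lemma~\ref{lsc}, $\liminf Z(H_b)\geq0$. It remains to let $b\to\infty$ in \eqref{step}.
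\end{proof}

\begin{proposition}\label{lower}
If $H-\Ca\in\HS$ or $H-\Gamma\in\HS$, then $\mathcal E(H)\leq\|\Pi V\|_2^2<\infty$.
\end{proposition}

\begin{proof}
Inspection of the matrix shows that $\Pi\Gamma^\flat\in\HS$, so $\Pi V\in\HS$ in both cases. By \eqref{gen}, finite real linear combinations of the operators $e_y\otimes e_y$, $y>0$, are dense in the space of self-adjoint Hilbert--Schmidt Hankel operators. In view of Lemma~\ref{lsc}, we may assume that $H-\Ca$ or $H-\Gamma$ is such a combination. Since $\|\Gamma^\flat f\|^2\leq\pi(\Gamma^\flat f,f)=\pi\int_0^1|\hat f(y)|^2dy$, we then have
\[
\|Vf\|\leq c\sup_{0<y\leq c}|\hat f(y)| .
\]
By Example~\ref{Car}, $\hat f^0_{z,b}(y)=\sqrt{2b}\,(y/b)^\kappa(y+b)^{-1}$ with $\Re\kappa>0$ for $\Re z>0$. So for large $b$,
\[
\|Ve_b\|+\|Vf^0_{z,b}\|\leq c\,b^{-1/2},\qquad z=\lambda+i\ve,\quad0<\lambda<\pi .
\]
In particular, $H_b\to\Ca$ strongly.

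Put $g=(K_b-z)^{-1}u_b$, and let $g^0$ be the same vector for $\Ca$. Then $(K_b-z)(g-g^0)=Vf^0_{z,b}$, whence
\[
|M_b(z)-M^0(z)|=|(g-g^0,u_b)+(g^0,Ve_b)|\leq c\,\ve^{-1}b^{-1/2}.
\]
Choose $\ve=b^{-1/5}$. Since $\Im M^0(z)\geq\max\{\ve,\sqrt{\pi^2-\lambda^2}\}$, we obtain
\[
\Im M_b(z)\geq(1-cb^{-1/10})\sqrt{\pi^2-\lambda^2}.
\]
Together with \eqref{Dconv}, this gives $\limsup_{b\to\infty}\int_0^\pi w\,\ell_b(\lambda+i\ve)d\lambda\leq0$. By Fatou's lemma, $\liminf\int_0^\pi w\,\ell_1(\lambda+i\ve)d\lambda\geq Z(H)$. As $\theta_b\leq1$, relations \eqref{q} and \eqref{Ib} imply that $\liminf\mathcal I_b\geq Z(H)$. Now let $b\to\infty$ in \eqref{loc}.
\end{proof}

\medskip

{\bf 5.4.} Let us prove Theorem~\ref{T4}. Since $\mathsf J\Pi\mathsf J=(I-S)/2$, we have $\|\Pi X\|_2^2+\|\Pi\mathsf JX\mathsf J\|_2^2=\|X\|_2^2$ for every bounded $X$. By \eqref{tau} and \eqref{flat}, $Z(H)+Z(H^\flat)=\int_0^\pi w\ln(1/\tau)d\lambda$. The terms $\beta$ cancel. Hence \eqref{SR} can be written as
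\[
\|\Pi(H-\Ca)\|_2^2+\|\Pi(H^\flat-\Ca)\|_2^2=\mathcal E(H)+\mathcal E(H^\flat).
\]
If the right-hand side is finite, then $\spec_{\rm ess}(H)\subset[0,\pi]$, and Proposition~\ref{upper} for $H$ and $H^\flat$ gives the inequality $\leq$. If the left-hand side is finite, Proposition~\ref{lower} gives the inequality $\geq$. This proves \eqref{SR} in all cases.

Condition (a) is equivalent to $\Tr F(H)<\infty$. Since the integrals in \eqref{Dconv} are finite, (b) is equivalent to the finiteness of the last term in \eqref{SR}. \qed

\smallskip

Finally, we prove Theorem~\ref{T5}. Its integral condition means that $Z(H)<\infty$.

Let $V_1=H-\Gamma\in\HS$. Then $Z(H)<\infty$ by Proposition~\ref{lower}. The moment matrices $\Gamma$ and $\Gamma S$ have spectra in $[0,\pi]$. So the essential spectra of $H$ and $K$ lie in $[0,\pi]$, and their negative parts belong to $\HS$. Since $H\leq\Ca+V_1$, the variational principle and Theorem~\ref{T4} give the condition on the eigenvalues of $H$ above $\pi$. The same condition for $K$ follows from $K^2\leq H^2$.

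Conversely, let the spectral conditions hold. By Proposition~\ref{upper}, $\Pi V_1=\Pi V+\Pi\Gamma^\flat\in\HS$. Multiplying by $S^*$, we get $(I+S^*)V_1\in\HS$. The Powers--St\o rmer inequality gives
\[
\big\||H|-|K|\big\|_2^2\leq\|H^2-K^2\|_1=\|u\|^2 .
\]
As the negative parts of $H$ and $K$ are in $\HS$, it follows that $(I-S^*)H=H-K\in\HS$. Obviously, $(I-S^*)\Gamma\in\HS$. Thus $(I\pm S^*)V_1\in\HS$ for both signs, and so $V_1\in\HS$. \qed

\appendix
\section{The function $U$}

\begin{lemma}\label{App}
Let $U$ be defined by the integral in \eqref{U}, and let $m>0$.
\begin{enumerate}[\rm(i)]
\item We have $F(x)=x^2-4x+U(x)$. The functions
\[
U'_\ve(x)=2\Re\int_0^\pi w(\lambda)\Big(\frac1{x+\lambda+i\ve}-\frac1{x-\lambda-i\ve}\Big)d\lambda
\]
satisfy $|U'_\ve(x)-U'(x)|\leq c\,\ve^{1/2}$ for $|x|\leq m$ and $0<\ve<1$.
\item There are odd real polynomials $G_n$ converging to $U$ in $C^1[-m,m]$ such that $\|Y(G_n)-Y(U)\|_1\to0$ uniformly over all self-adjoint Hankel operators with $\|H\|\leq m$. On this set $\Tr Y(U)$ is bounded and strongly continuous.
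\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $U$ is the boundary value of $\Re\mathcal U$, where $\mathcal U(z)=2\int_0^\pi w(\lambda)\ln\frac{z+\lambda}{z-\lambda}d\lambda$. Also $U'_\ve(x)=\Re\mathcal U'(x+i\ve)$. Integration by parts gives
\[
\int_0^1y^{2k}\arccosh\frac1y\,dy=\frac\pi2\binom{2k}k\frac{4^{-k}}{2k+1}.
\]
Expanding in powers of $z^{-1}$ and comparing with the series for $\arcsin$, we find that
\[
\mathcal U'(z)=4-4\pi^{-1}z\arcsin(\pi/z),\qquad z\notin[-\pi,\pi].
\]
This function is H\"older continuous with exponent $1/2$ on bounded subsets of the closed upper half-plane, which gives the estimate. Its real part equals $4-2|x|$ on $[-\pi,\pi]$ and $4-2x+4\pi^{-1}x\arccos(\pi/x)$ for $x>\pi$. Since $U$ is odd, the formula for $F$ follows.

(ii) Consider the block operators
\[
\mathbf H=\begin{pmatrix}0&H\\H&0\end{pmatrix},\quad\mathbf K=\begin{pmatrix}0&K\\K&0\end{pmatrix},\quad\mathbf J=\begin{pmatrix}S^*&0\\0&I\end{pmatrix}.
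\]
The only nonzero entry of $\mathbf K\mathbf J-\mathbf J\mathbf H$ is $-u\otimes e$, so its trace norm is at most $m$. For odd $G$, the upper right entry of $G(\mathbf K)\mathbf J-\mathbf JG(\mathbf H)$ is $Y(G)$. Telescoping and Duhamel's formula therefore give
\[
\|Y(x^{2k+1})\|_1\leq(2k+1)m^{2k+1},\qquad\|Y(\sin sx)\|_1\leq m|s| .
\]
The function $U'$ is H\"older continuous and locally of bounded variation. After a smooth even cut-off and periodization of $U$, Zygmund's theorem on absolutely convergent Fourier series shows that $U(x)=\sum_kg_k\sin(ks_0x)$ on $[-m,m]$ for some $s_0>0$, with $\sum k|g_k|<\infty$. We obtain $G_n$ by truncating this series and replacing the sines by their Taylor polynomials.

If $G(x)=xp(x^2)$ is a polynomial, then $Y(G)=S^*H\big(p(H^2-u\otimes u)-p(H^2)\big)$. This is a finite sum of operators $S^*H^je\otimes H^ke$ whose coefficients are polynomials in the numbers $(H^le,e)$. So $\Tr Y(G)$ is bounded and strongly continuous, and these properties pass to the uniform limit. The same representation shows that, at the scale $a$, the operator $Y(G)$ is differentiable in $a$ in the trace norm, as was used in \eqref{s2}.
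\end{proof}

\end{document}
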